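# An embedding of the Fréchet distance into 1D with polylogarithmic distortion

Claude

*Autonomous unpublished manuscript*

**Abstract.** Blank and Driemel showed that the exact Fréchet distance is easier on the line than in the plane. We show that this separation disappears once a polylogarithmic factor is allowed. Consider polygonal curves of complexity at most $n$ in $[0,U]^d$, and let $N=ndU$. We construct a random map that turns each such curve of complexity $m$ into a time series of complexity $O(md^2\log^5N)$. The map never increases the continuous Fréchet distance. With high probability, it decreases a given distance of at least 1 by a factor of only $O(d\log^3N)$. We assume nothing about packedness or edge lengths. In comparison, projecting onto a random line can lose a factor linear in $n$.

For a given threshold, the construction takes near-linear time. Hence, every approximation algorithm for time series yields one for curves in any fixed dimension, at a polylogarithmic cost in time and accuracy. Our key lemma shows that a single random Lipschitz function $\mathbb R^d\to\mathbb R$ suffices to tell good matchings from bad ones. We also show that every such function loses a factor of $\Omega(\sqrt{\log n})$.

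## 1 Introduction

Alt and Godau [AG95] gave a near-quadratic algorithm for the Fréchet distance in every fixed dimension. Since then, 1-dimensional curves, or *time series*, have acquired a theory of their own. They have signatures [DKS16], which led to clustering algorithms and near neighbor data structures [DP21, BDNP22]. They also have simplifications that do not increase distances [HO24]. Blank and Driemel [BD24] used signatures to compute the distance between time series of complexities $n\ge m$ in $O(m^2\log^2n+n\log n)$ time. In the plane, the Orthogonal Vectors Hypothesis (OVH) excludes such a bound [Bri14], even for $(3-\varepsilon)$-approximations in the maximum norm [Bla26]. On the other hand, the quadratic lower bound for the balanced case already holds in 1D [BOS19]. This leaves the question of how much simpler the line really is.

In this paper, we show that it is simpler by at most polylogarithmic factors. The Fréchet distance in any fixed dimension embeds into the Fréchet distance of time series, with polylogarithmic distortion and a polylogarithmic increase in complexity.

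**Spirals and masks.** We scatter cubes at random and assign a random word to each. We then define a function $\Phi:\mathbb R^d\to\mathbb R$ that oscillates with growing amplitude towards the interior of each cube. The signs of the oscillations spell the word. If a curve enters a cube deeply, then the word can be read from the successive records of $|\Phi|$, however often the curve turns back. A second curve is unlikely to produce the same records outside this cube. So a good matching of the two images must bring the curves close together at regular intervals.

Applying $\Phi$ to a long edge would create too many vertices. We therefore suppress $\Phi$ by a *mask*, which is open only on $O(d\log N)$ short pieces per edge. The mask depends on the curve, but it is stable under the Fréchet distance.

Several ingredients are adapted from elsewhere. The cubes are a variant of the ball partitioning of Andoni and Indyk [AI06]. The mask measures flatness at all scales, as do the $\beta$-numbers of Jones [Jon90]. Observing a random labelling along a path is reminiscent of scenery problems [BK96].

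**Dimension reduction for curves.** The closest earlier work is by Driemel and Krivošija [DK18]. They analyzed the projection onto a random line and showed that, in the worst case, it degrades the discrete Fréchet distance by a factor linear in the complexity. Johnson–Lindenstrauss maps preserve the continuous distance up to $1+\varepsilon$, but their target dimension is logarithmic [MMR19, PR22, ELM26]. For the edit distance, a comparable statement is the reduction to the binary alphabet by Bhattacharya, Dey, Goldenberg and Koucký [BDGK24]. Replacing symbols by codewords does not work directly for curves, because one point may be matched to arbitrarily many vertices.

**Distance approximation.** Cheng, Huang and Zhang [CHZ25] obtained a constant factor in strongly subquadratic time, and van der Horst and Ophelders [HO26] improved the factor to $3+\varepsilon$. Huang, Wang and Zhang [HWZ26] obtain a constant factor, depending on $\varepsilon$, in $O(n^{1+\varepsilon})$ time. To our knowledge, it is open whether a polylogarithmic factor is possible in $n\operatorname{polylog}n$ time. For polynomially bounded spread, our results reduce this question to time series with $\operatorname{polylog} n$ distinct values.

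**Our Results.** Our main result is the embedding of Theorem 10. It has distortion $O(d\log^3N)$ and maps every curve separately. Allowing images of near-quadratic complexity gives one map that works for all pairs of curves at once (Corollary 13). Theorem 15 is the algorithmic version: a near-linear time reduction from the continuous distance in $\mathbb R^d$ to the continuous or discrete distance in 1D. The embedding extends to the discrete Fréchet distance over every finite metric space (Corollary 17). Finally, among maps of the form $P\mapsto f\circ P$, a loss of $O(d\log^3n)$ is achievable for curves of polynomial length (Corollary 9), and a loss of $\Omega(\sqrt{\log n})$ is unavoidable (Theorem 18).

## 2 Preliminaries

Throughout, $|\cdot|$ denotes the maximum norm on $\mathbb R^d$. Any other $\ell_p$-norm changes distances by a factor of at most $d$. A *curve* is a continuous map of finite length from a compact interval to $\mathbb R^d$. The *complexity* of a polygonal curve is its number of vertices, and a *time series* is a polygonal curve in $\mathbb R$. We write $P[J]$ for the restriction of $P$ to a compact interval $J$. The *chord* of a curve is the segment from its first to its last point.

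A *matching* of $P$ and $Q$ consists of two continuous non-decreasing surjections from $[0,1]$ onto their domains. Once a matching is fixed, $P(t)$ and $Q(t)$ denote the positions at the common time $t\in[0,1]$. Its *cost* is $\max_t|P(t)-Q(t)|$. The Fréchet distance $d_F(P,Q)$ is the infimum of the costs of all matchings.

Several time series can be combined into one by the usual device of separating them with spikes. We prove the following version in the appendix.

**Lemma 1.** *Let $M>0$. To every list $X=(X_1,\dots,X_k)$ of time series with values in $[-M,M]$ we can assign a time series $\operatorname{join}(X)$, of complexity linear in their total complexity, such that any two lists of equal length satisfy*
$$\tfrac13\max_i d_F(X_i,Y_i)\le d_F(\operatorname{join}(X),\operatorname{join}(Y))\le\max_i d_F(X_i,Y_i).$$

### 2.1 The bend of a curve

We need a measure for the deviation from a segment that can be computed quickly in any dimension.

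**Definition 2 (bend).** Let $P=(p_1,\dots,p_d)$ be a curve. Define
$$\operatorname{rise}_i=\max_{s\le t}\,(p_i(t)-p_i(s)),\qquad \operatorname{fall}_i=\max_{s\le t}\,(p_i(s)-p_i(t)),$$
$$\operatorname{width}_{ij}=\min_{\max(|u|,|v|)=1}\operatorname{diam}(up_i+vp_j)\qquad(i\ne j).$$
Then $\operatorname{bend}(P)$ is the largest of the numbers $\min(\operatorname{rise}_i,\operatorname{fall}_i)$ and $\operatorname{width}_{ij}$.

**Lemma 3.**

(a) *The bend of a segment is zero. The bend is at most the diameter, and it does not increase when we pass to a subcurve.*

(b) *$|\operatorname{bend}(P)-\operatorname{bend}(Q)|\le4\,d_F(P,Q)$.*

(c) *Every curve $P$ has a matching with its chord of cost at most $4\operatorname{bend}(P)$.*

*Proof.* Parts (a) and (b) follow directly from the definition. For (c), let $[a,b]$ be the domain, $\sigma=\operatorname{bend}(P)$ and $\Lambda=|P(b)-P(a)|$.

In each coordinate, the rise or the fall is at most $\sigma$. So $p_i$ stays within $\sigma$ of the interval between $p_i(a)$ and $p_i(b)$. If $\Lambda\le2\sigma$, then every matching with the chord has cost at most $3\sigma$.

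Now let $\Lambda>2\sigma$. After a reflection, we may assume $p_i(b)-p_i(a)=\Lambda$ for some $i$, and then $\operatorname{fall}_i\le\sigma$. Match $P(t)$ to the point $c(t)$ of the chord with $i$-th coordinate
$$c_i(t)=\min\Big(p_i(b),\ \max_{s\le t}p_i(s)\Big).$$
This is a matching, and $|p_i(t)-c_i(t)|\le\sigma$.

For $j\neq i$, let $(u,v)$ attain $\operatorname{width}_{ij}$. We have $|v|\ge1/2$. Otherwise $|u|=1$, and the values of $up_i+vp_j$ at $a$ and $b$ differ by at least $\Lambda/2>\sigma$. The value $uc_i(t)+vc_j(t)$ lies between those two values. Hence
$$|u(p_i(t)-c_i(t))+v(p_j(t)-c_j(t))|\le\sigma,$$
which gives $|p_j(t)-c_j(t)|\le4\sigma$. ∎

### 2.2 Simplification in 1D

The next lemma uses the *play operator* from the theory of hysteresis [KP89]. It serves the same purpose as the truncated smoothing in [HO24].

**Lemma 4.** *To every curve $x$ in $\mathbb R$ we can assign a time series $\bar x$ of complexity at most $2+2\operatorname{length}(x)$, such that $d_F(x,\bar x)\le1/4$ and $d_F(\bar x,\bar y)\le d_F(x,y)$ for all $x,y$.*

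*Proof.* Let $h=1/4$ and
$$\bar x(t)=\max_{s\le t}\ \min\Big(x(s)-h,\ \min_{[s,t]}x+h\Big).$$
Taking $s=t$ shows $\bar x(t)\ge x(t)-h$, and every term is at most $x(t)+h$. The formula commutes with reparametrization and is 1-Lipschitz in the supremum norm. This proves both inequalities.

Split the domain into at most $1+2\operatorname{length}(x)$ intervals on which $x$ has diameter at most $2h$. Let $[a,b]$ be one of them. Let $m(t)$ and $M(t)$ be the minimum and maximum of $x$ on $[a,t]$. Separating the cases $s\le a$ and $s\ge a$ gives
$$\bar x(t)=\max\big(\min(\bar x(a),m(t)+h),\ M(t)-h\big)\qquad\text{for }t\in[a,b].$$
If $\bar x(a)\le m(b)+h$, this equals $\max(\bar x(a),M(t)-h)$. Otherwise, it equals $\min(\bar x(a),m(t)+h)$. In both cases $\bar x$ is continuous and monotone on $[a,b]$. So, up to reparametrization, it is a time series of the stated complexity. ∎

## 3 Key Lemma

Fix an integer $B\ge2$, the length of the random words, and set
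$$A=4B,\qquad H=4B^2,\qquad R=4dH,\qquad D=2BR=32dB^3.$$
Note that $D\ge32A$.

**The random function.** For a word $w\in\{-1,1\}^B$, consider the time series
$$\langle0,\ 4w_1,\ 8w_2,\ \dots,\ 4Bw_B\rangle.$$
Its length is at most $\sum_{j=1}^B(8j-4)=H$. The *spiral* $\pi_w:[0,H]\to[-A,A]$ traverses it at unit speed and then stays at its last point.

Take $B$ grids of half-open cubes of side length $R$, shifted independently and uniformly at random. Every cube $c$ of every grid is *active* with probability $1/B$ and receives a uniformly random word $w(c)$. All these choices are independent. Set $h_c(z)=\min(H,\operatorname{dist}(z,\mathbb R^d\setminus c))$ if $c$ is active, and $h_c=0$ otherwise. Define
$$u_c(z)=\max\Big(0,\ h_c(z)-\max_{c'\ne c}h_{c'}(z)\Big),\qquad \Omega_c=\{z\mid u_c(z)>0\}.$$
The functions $u_c$ are 2-Lipschitz. The sets $\Omega_c\subseteq c$ are open and pairwise disjoint. Finally, let
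$$\Phi(z)=\begin{cases}\pi_{w(c)}(u_c(z))&\text{if }z\in\Omega_c,\\ 0&\text{if }z\text{ lies in no }\Omega_c.\end{cases}$$

The function $\Phi$ is 2-Lipschitz. This is clear on the closure of each $\Omega_c$. If $z\in\Omega_c$ and $z'\notin\Omega_c$, then the segment $\overline{zz'}$ contains a boundary point $y$ of $\Omega_c$. This point lies in none of the sets $\Omega_{c'}$. Hence $|\Phi(z)|\le2|z-y|$ and $|\Phi(z')|\le2|z'-y|$.

**Definition 5 (dive, mask, trace).** A *dive* of a curve $P$ into a cube $c$ is an interval $[a,b]$ such that $u_c(P(a))=0$, $u_c(P(b))=H$, and $P(t)\in\Omega_c$ for $a<t\le b$.

A *mask* for $P$ is a function $W_P$ from the domain of $P$ to $[0,A]$ that is 1-Lipschitz with respect to arc length. It is *open* at $t$ if $W_P(t)=A$. The *trace* of $P$ is the curve
$$x_P(t)=\operatorname{median}\big(-W_P(t),\ \Phi(P(t)),\ W_P(t)\big).$$

The trace is 2-Lipschitz with respect to the arc length of $P$. It equals $\Phi\circ P$ wherever the mask is open. We first show that dives are frequent.

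**Lemma 6.** *Let $P$ have length at most $L$, where $L\ge1$. With probability at least $1-4LBe^{-B/11}$, every subcurve of diameter at least $D$ contains a dive.*

*Proof.* Call the points of $P$ at integer arc length *samples*. There are at most $2L$ of them. Consider a sample $z_0$ that is followed on $P$ by a point at distance $BR$ from it. For $k=1,\dots,B$, let $z_k$ be the first point after $z_0$ at distance $kR$ from it. The points $z_0,\dots,z_B$ have pairwise distance at least $R$, so no cube contains two of them.

Call a point *deep* in a grid if its distance to the complement of its cube is at least $H$. This has probability $(1-2H/R)^d\ge1/2$. By Hoeffding's inequality, each of $z_1,\dots,z_B$ is deep in at least $B/4$ grids, except with total probability $Be^{-B/8}$.

Fix such shifts. Consider the event that exactly one cube containing $z_k$ is active and that $z_k$ is deep in this cube. Its probability is at least
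$$\frac B4\cdot\frac1B\Big(1-\frac1B\Big)^{B-1}\ge\frac1{4e}>\frac1{11}.$$
These $B$ events concern disjoint sets of cubes, so they are independent. Except with probability $e^{-B/11}$, we therefore have $u_c(z_k)=H$ for some $k$ and $c$. Since $u_c(z_0)=0$, there is a dive between $z_0$ and $z_k$. A union bound over the samples gives a failure probability of at most $4LBe^{-B/11}$.

Now take a subcurve of diameter at least $D=2BR$, and let $z_0$ be its first sample. Some point of the subcurve has distance at least $BR$ from $z_0$. This point comes after $z_0$, because all earlier points are within distance 1 of it. So the subcurve contains $z_0,\dots,z_B$, and with them the dive. ∎

Next, we show that a dive reveals the word of its cube. Let $y$ be a curve in $\mathbb R$ and $|y(a)|\le1$. The *word read from $a$* has as its $j$-th letter, for $j=1,\dots,B$, the sign of $y$ at the first time after $a$ with $|y|=4j-2$. It is undefined if one of these times does not exist.

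**Lemma 7.**

(a) *At most $\operatorname{length}(y)$ different words can be read from a curve $y$.*

(b) *Let $[a,b]$ be a dive of $P$ into $c$, and let $|y-\Phi\circ P|\le1$ on $[a,b]$. Then the word read from $a$ is $w(c)$.*

*Proof.* (a) The word depends only on the connected component of $\{t\mid|y(t)|<2\}$ that contains the starting time. If the word is defined, then $|y|$ rises from at most 1 to 2 on the closure of this component. So the component contributes at least 1 to the length of $y$.

(b) Let $w=w(c)$ and $x=\Phi\circ P$. On $[a,b]$ we have $x=\pi_w\circ u_c\circ P$, and in particular $|y(a)|\le1$. Let $\tau\in[a,b]$ be the first time at which $u_c\circ P$ reaches the parameter of the vertex $4jw_j$ of the spiral. Then $|y(\tau)|\ge4j-1$. So the first time $t$ after $a$ with $|y(t)|=4j-2$ precedes $\tau$.

We have $|x(t)|\ge4j-3>4(j-1)$. Before the vertex $4jw_j$, the spiral attains such absolute values only on the edge leading to that vertex, and only with sign $w_j$. Since $|x(t)-y(t)|\le1<|y(t)|$, the sign of $y(t)$ is also $w_j$. ∎

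**Lemma 8 (Key Lemma).** *Let $P$ and $Q$ be curves of length at most $L$, where $L\ge1$, with masks that do not depend on $\Phi$. With probability at least $1-16L^2Be^{-B/11}$, the following holds for all matchings with $|x_P-x_Q|\le1$ simultaneously.*

*If one of the two curves has diameter at least $D$ on a time interval $J$, and its mask is open throughout $J$, then $|P(t)-Q(t)|\le R$ for some $t\in J$.*

*Proof.* We treat the case that the curve in question is $P$ and then double the failure probability. Fix the shifts and the active cubes. They determine the dives. If $P$ dives into $c$, then $c$ contains a sample of $P$, because $H>1$. So there are at most $2LB$ such cubes.

For such a cube $c$, let $y^c$ be the trace of $Q$ obtained by replacing $\Phi$ with 0 on $\Omega_c$. The modified function is still 2-Lipschitz, so $y^c$ has length at most $2L$. Moreover, $y^c$ does not depend on $w(c)$. By Lemma 7(a), the probability that $w(c)$ can be read anywhere in $y^c$ is at most $2L\cdot2^{-B}$.

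Assume that this happens for none of these cubes, and that the conclusion of Lemma 6 holds for $P$. These assumptions fail with probability at most
$$4L^2B\,2^{-B}+4LBe^{-B/11}\le8L^2Be^{-B/11},$$
and they do not refer to any matching.

Now take a matching and an interval $J$ as in the statement. Then $J$ contains a dive $[a,b]$ of $P$ into some cube $c$, and $x_P=\Phi\circ P$ on $[a,b]$. Suppose that $Q$ avoids $\Omega_c$ during $[a,b]$. Then $y^c=x_Q$ on $[a,b]$, and $w(c)$ can be read in $y^c$ by Lemma 7(b). This is a contradiction. Hence $Q(t)\in c$ for some $t\in[a,b]$. Since $P(t)$ lies in the closure of $c$, we get $|P(t)-Q(t)|\le R$. ∎

With masks that are open everywhere, the key lemma shows that $\Phi$ preserves the quality of every individual matching.

**Corollary 9.** *For every $L\ge2$ there is a random 2-Lipschitz function $\Phi:\mathbb R^d\to\mathbb R$ and a number $D=O(d\log^3L)$ with the following property. Let $P$ and $Q$ have length at most $L$, and let $\operatorname{diam}P\ge D$. With probability at least $1-1/L$, every matching that has cost at most 1 for $\Phi\circ P$ and $\Phi\circ Q$ has cost at most $3D$ for $P$ and $Q$.*

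*Proof.* Apply Lemma 8 with a suitable $B=O(\log L)$ and $W_P=W_Q=A$. Given a time $t$, grow an interval around $t$ until one of the curves has diameter $D$ on it. At some time in this interval, the curves are within distance $R$. So $|P(t)-Q(t)|\le R+2D\le3D$. ∎

## 4 The Embedding

Fix $n,d\ge1$ and $U\ge2$, and let $N=ndU$. Set $L=34DnU$. Choose $B\geq 2$ minimal such that
$$16L^2Be^{-B/11}\le1/N.$$
Since $L=O(B^3N)$, we have $B=O(\log N)$ and $D=O(d\log^3N)$. We draw $\Phi$ once and use it for all curves.

**The Construction.** A *scale* is a power of two $\lambda$ with $1/(34D)\le\lambda\le U$. Let $P$ be a polygonal curve in $[0,U]^d$.

- **Step (A).** For every scale $\lambda$, equip the curve $P/\lambda$ with the mask defined in Section 4.1.
- **Step (B).** Form its trace $x_{P/\lambda}$.
- **Step (C).** Simplify the trace by Lemma 4 and multiply it by $\lambda$. Call the result $Y_\lambda(P)$.
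- **Step (D).** Form the list of all $Y_\lambda(P)$ and of the $2d$ coordinates of the endpoints of $P$, each viewed as a one-point time series. Join this list by Lemma 1 with $M=(A+1)U$, and divide by 4. The result is $\Psi(P)$.

**Theorem 10.** *There is a number $K=O(d\log^3N)$ such that the random map $\Psi$ has the following properties for polygonal curves $P,Q$ in $[0,U]^d$.*

(a) *If $P$ has complexity $m$, then $\Psi(P)$ always has complexity $O(md^2\log^5N)$.*

(b) *It always holds that $d_F(\Psi(P),\Psi(Q))\le d_F(P,Q)$.*

(c) *If $P$ and $Q$ have complexity at most $n$ and $d_F(P,Q)\ge1$, then $d_F(\Psi(P),\Psi(Q))\ge d_F(P,Q)/K$ with probability at least $1-1/N$.*

The threshold 1 in (c) only fixes the unit. Thus $U$ is the ratio between the extent of the curves and the smallest distance of interest.

*Proof.* We use Lemmas 11 and 12, which are proved below.

(a) There are $O(\log N)$ scales. By Lemma 11(c), each trace has length $O(mdD\log L)=O(md^2\log^4N)$. Now apply Lemmas 4 and 1.

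(b) Lemmas 11(a) and 4 give $d_F(Y_\lambda(P),Y_\lambda(Q))\le4d_F(P,Q)$. Corresponding endpoint coordinates differ by at most $d_F(P,Q)$. The claim follows from Lemma 1.

(c) Let $\delta=d_F(P,Q)\in[1,U]$. Choose the scale $\lambda$ with $17D\lambda<\delta\le34D\lambda$. The curves $P/\lambda$ and $Q/\lambda$ have length at most $L$ and distance more than $17D$. By Lemma 12, with probability at least $1-1/N$, one of two cases occurs. In the first case, two corresponding endpoints of $P$ and $Q$ have distance more than $R\lambda$. In the second case, the two traces have distance at least 1, and so $d_F(Y_\lambda(P),Y_\lambda(Q))\ge\lambda/2$ by Lemma 4. In both cases, Lemma 1 gives
$$d_F(\Psi(P),\Psi(Q))\ge\frac\lambda{24}\ge\frac\delta{816D}.\qquad∎$$

### 4.1 Step (A): The mask

We open the mask where the curve crosses a grid of width $\rho$ and is not straight at scale $\rho$. Both conditions are imposed gradually, so that the mask is stable.

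For $\rho>0$ and a curve $P=(p_1,\dots,p_d)$, define
$$\operatorname{cross}_\rho(P)=\max_i\ \max_{g\in\rho\mathbb Z}\ \min(\max p_i-g,\ g-\min p_i).$$
This number is positive exactly if $P$ has points strictly on both sides of a hyperplane $z_i=g$ with $g\in\rho\mathbb Z$. For $F\in\{\operatorname{bend},\operatorname{cross}_\rho\}$ and $r>0$, define the localized version
$$F^{\,r}(t)=\max_{J\ni t}\ \min\Big(F(P[J]),\ r-\max_{s\in J}|P(s)-P(t)|\Big),$$
where $J$ ranges over the compact intervals of the domain. Let $\rho$ range over the numbers $D,2D,4D,\dots$ that are at most $L$. We set
$$W_P(t)=\operatorname{median}\Big(0,\ A,\ \max_\rho\ \min\big(\operatorname{bend}^{5\rho}(t),\ \operatorname{cross}_\rho^{3D}(t)\big)\Big).$$

This is a mask. Indeed, let $t$ and $t'$ be at arc length $\varepsilon$ from each other. An interval $J\ni t$ can be extended to contain $t'$. This does not decrease $F(P[J])$, and the second term of the minimum, now measured from $P(t')$, decreases by at most $\varepsilon$. So $F^{\,r}$ is 1-Lipschitz with respect to arc length.

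**Lemma 11.**

(a) *$d_F(x_P,x_Q)\le4d_F(P,Q)$.*

(b) *Let $P$ have length at most $L$. Every subcurve of bend at least $2D$ contains a subcurve of diameter at least $D$ on which $W_P$ is open.*

(c) *If $P$ has complexity $m$, then $W_P$ vanishes outside $O(md\log L)$ pieces of edges, each of length at most $6D$. In particular, $x_P$ has length $O(mdD\log L)$.*

*Proof.* (a) The definitions commute with reparametrization. Take a matching of cost $\varepsilon$. On every time interval, the bends of the two curves differ by at most $4\varepsilon$, and their values of $\operatorname{cross}_\rho$ by at most $\varepsilon$. The second terms of the minimum differ by at most $2\varepsilon$. So $|W_P-W_Q|\le4\varepsilon$. Also $|\Phi\circ P-\Phi\circ Q|\le2\varepsilon$, and hence $|x_P-x_Q|\le4\varepsilon$.

(b) Let $P[J]$ be the shortest prefix of the subcurve with diameter at least $2D$ and bend at least $A$. It exists by Lemma 3. Let $\Delta$ be its diameter, and choose $\rho$ with $2\rho\le\Delta<4\rho$. The interval $J$ shows that
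$$\operatorname{bend}^{5\rho}(t)\ge\min(A,\rho)=A\qquad\text{for all }t\in J.$$
It suffices to find $J^*\subseteq J$ with $D\le\operatorname{diam}P[J^*]\le2D$ and $\operatorname{cross}_\rho(P[J^*])\ge A$. Then $\operatorname{cross}^{3D}_\rho\ge A$ on $J^*$, so the mask is open there.

By minimality and continuity, $\Delta=2D$ or $\operatorname{bend}(P[J])=A$.

If $\Delta=2D$, then $\rho=D$, and some coordinate ranges over an interval of length $2D$. So $\operatorname{cross}_\rho(P[J])\ge D/2$, and we take $J^*=J$.

Otherwise, $P[J]$ has a matching of cost at most $4A$ with its chord, by Lemma 3(c). The chord has length at least $\Delta-8A\ge\rho+24A$. Take a coordinate that attains this length. Its range on the chord contains a multiple of $\rho$ at distance at least $5A$ from both ends. Choose a subsegment of the chord of length $D+8A$ for which this still holds. The subcurve $P[J^*]$ matched to it has diameter between $D$ and $D+16A\le2D$, and it satisfies $\operatorname{cross}_\rho(P[J^*])\ge A$.

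(c) Let $P(t)$ lie on the edge $e$, and let $W_P(t)>0$ due to the grid width $\rho$. Since $\operatorname{bend}^{5\rho}(t)>0$ and segments have bend zero, $P(t)$ is within $5\rho$ of an endpoint of $e$. Since $\operatorname{cross}_\rho^{3D}(t)>0$, it is also within $3D$ of an endpoint of $e$, or of a point where $e$ crosses a hyperplane $z_i\in\rho\mathbb Z$ transversally. Such a crossing point is within $8\rho$ of an endpoint of $e$. There are at most $18d$ of these points for each $e$ and $\rho$. This gives the pieces. The trace is 2-Lipschitz on them and zero elsewhere. ∎

### 4.2 Step (B): The trace at one scale

**Lemma 12.** *Let $P$ and $Q$ have length at most $L$. Assume that their first points, and also their last points, are within distance $R$. If $d_F(P,Q)>17D$, then $d_F(x_P,x_Q)\ge1$ with probability at least $1-1/N$.*

*Proof.* Assume the conclusion of Lemma 8, and suppose that some matching has $|x_P-x_Q|\le1$. The set
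$$Z=\{t\mid|P(t)-Q(t)|\le R\}$$
is closed and contains 0 and 1. Let $(a,b)$ be a component of its complement.

On every compact subinterval of $(a,b)$, both curves have bend less than $2D$. Otherwise, Lemmas 11(b) and 8 would give a point of $Z$ in it. By continuity, both bends on $[a,b]$ are at most $2D$. So each of the two subcurves is within distance $8D$ of its chord. The two chords are within distance $R$ of each other, because $a,b\in Z$. Therefore
$$d_F(P[a,b],Q[a,b])\le16D+R\le17D.$$

By uniform continuity, only finitely many components contain a time with $|P(t)-Q(t)|\ge D$. We rematch the curves on these components and keep the matching elsewhere. This shows $d_F(P,Q)\le17D$, a contradiction. ∎

This completes the proof of Theorem 10. Since the map never expands distances, independent repetitions give an embedding of the whole space.

**Corollary 13.** *There is a map $\Psi^*$ from the curves of complexity at most $n$ in $[0,U]^d$ to time series of complexity $O(n^2d^3\log^5N)$ such that*
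$$\frac{d_F(P,Q)}{12K}\le d_F(\Psi^*(P),\Psi^*(Q))\le d_F(P,Q)$$
*for all $P,Q$ with $d_F(P,Q)\ge2$.*

*Proof.* Let $\eta=1/(12K)$. Rounding vertices to a grid gives a family of $N^{O(nd)}$ curves such that every curve is within distance $\eta$ of a member. Take $O(nd)$ independent copies of $\Psi$. By a union bound, there is an outcome in which every pair of members at distance at least 1 satisfies the inequality in Theorem 10(c) for some copy. Let $\Psi^*$ be the join of these copies. It does not expand distances.

The roundings of $P$ and $Q$ have distance at least $d_F(P,Q)/2\ge1$. Hence
$$d_F(\Psi^*(P),\Psi^*(Q))\ge\frac{d_F(P,Q)}{6K}-2\eta\ge\frac{d_F(P,Q)}{12K}.\qquad∎$$

## 5 A Reduction in Near-Linear Time

A decision algorithm needs only one scale, and an approximation of the trace suffices. We work on a real RAM with the floor function and keep the parameters of Section 4.

**Lemma 14.** *Let $P$ have complexity $m\le n$ and length at most $L$, and let $0<\eta\le1$. We can compute a time series $z_P$ with $d_F(z_P,x_P)\le\eta$, edges of length at most $\eta$, and complexity $O(\eta^{-1}md^2\log^4N)$. Its vertices are multiples of $\eta/4$. The running time is $\eta^{-1}m\cdot\operatorname{poly}(d,\log(N/\eta))$.*

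*Proof.* List the pieces described in the proof of Lemma 11(c). Place points on them at spacing at most $\eta/8$, including their endpoints. At each point, evaluate $x_P$ up to an error of $\eta/8$ and round to the nearest multiple of $\eta/4$. Let $z_P$ interpolate these values in their order along $P$. Between consecutive points, $x_P$ varies by at most $\eta/4$ or vanishes. This gives the bounds on distance, edge length and complexity. It remains to describe one evaluation.

The value of $\Phi$ at a point depends only on the $B$ cubes containing it. We draw the random bits of a cube when it is first used and keep them in a dictionary shared by the input curves.

For the mask, we build a balanced binary tree on the edges of $P$. Each node stores the bounding box of its subcurve, the rise and fall of each coordinate, and the convex hull of the projection to each pair of coordinates. This takes $O(d^2m\log^2 (2m))$ time. A subcurve decomposes into $O(\log m)$ nodes and at most two partial edges. These give its rises, its falls and its value of $\operatorname{cross}_\rho$. The diameter of $up_i+vp_j$ is found by extreme point queries on the hulls. It is convex in $v$ for $u=1$, and in $u$ for $v=1$. So ternary search finds $\operatorname{width}_{ij}$ up to an error of $\eta/32$ in $O(\log(L/\eta))$ steps.

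For $0\le v\le A$, we have $F^{\,r}(t)\ge v$ if and only if $F(P[J_v])\ge v$. Here $J_v$ is the maximal interval around $t$ on which $P$ stays within $r-v$ of $P(t)$. We find $J_v$ by searching the bounding boxes. Since $F(P[J_v])$ is non-increasing in $v$, binary search determines $F^{\,r}(t)$, truncated to $[0,A]$, up to an error of $\eta/8$. We do this for each of the $O(\log L)$ grid widths. ∎

**Theorem 15.** *Let $1\le\alpha\le U$. Suppose that the continuous or the discrete Fréchet distance of time series of complexity at most $k$ can be $\alpha$-approximated in time $T(k)$. Let $P,Q$ be curves of complexity at most $n$ in $[0,U]^d$, and let $\delta\ge1$. Then we can distinguish*
$$d_F(P,Q)\le\delta\qquad\text{from}\qquad d_F(P,Q)>272\,\alpha D\,\delta,$$
*where $D=O(d\log^3N)$, with one-sided error probability at most $1/N$. The running time is*
$$T\big(O(\alpha nd^2\log^4N)\big)+\alpha n\cdot\operatorname{poly}(d,\log N).$$
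*The algorithm is called once, on time series whose vertices take $O(\alpha\log N)$ different values.*

*Proof.* Reject if two corresponding endpoints have distance more than $\delta$. Otherwise, let $\eta=1/(16\alpha)$ and $\lambda=\delta/\eta$. Apply Lemma 14 to $P/\lambda$ and $Q/\lambda$, and call the results $z$ and $z'$.

If $d_F(P,Q)\le\delta$, then $d_F(z,z')\le4\eta+2\eta$ by Lemma 11(a). The discrete distance is at least the continuous one and exceeds it by at most the longest edge length [EM94]. So both distances are at most $7\eta$.

If $d_F(P,Q)>272\alpha D\delta=17D\lambda$, then Lemma 12 applies. With probability at least $1-1/N$, both distances are at least $1-2\eta\ge14\alpha\eta$. An $\alpha$-approximation separates the two cases. ∎

Some loss is necessary here. Suppose that a near-linear time reduction to the continuous distance in 1D kept both complexities near-linear and lost a factor of only $3-\varepsilon$. Combined with the algorithm of [BD24], it would contradict the OVH-based lower bound of [Bla26].

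### 5.1 The discrete distance and general metric spaces

Let $d_{dF}$ denote the discrete Fréchet distance. For a sequence $P=(p_1,\dots,p_m)$ of points in $\mathbb R^d$, let $\widehat P$ be the polygonal curve in $\mathbb R^{d+1}$ that visits the points $(p_i,0)$ in order. Between $(p_i,0)$ and $(p_{i+1},0)$, it has the additional vertex
$$\Big(\frac{p_i+p_{i+1}}2,\ \frac{|p_i-p_{i+1}|}2\Big).$$

**Lemma 16.** *$\frac12d_{dF}(P,Q)\le d_F(\widehat P,\widehat Q)\le d_{dF}(P,Q)$.*

*Proof.* Take a discrete matching of cost $\delta$. If both sequences advance, then the two additional vertices are within distance $\delta$, and we interpolate linearly. If only one advances, then its additional vertex has height at most $\delta$. By convexity, it is within $\delta$ of the waiting point. This proves the upper bound.

Now take a matching of $\widehat P$ and $\widehat Q$ of cost $\varepsilon$. Round every position to the nearest original vertex along its curve, breaking ties forward. Consider the times at which at least one curve is at an original vertex. The rounded index pairs at these times form a monotone sequence in which every index occurs. So they form a discrete matching. At such a time, the other curve has height at most $\varepsilon$, and its height equals its distance to the rounded vertex. So the discrete matching has cost at most $2\varepsilon$. ∎

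Every metric space with $k\ge2$ points embeds into $\ell_\infty^{O(\log^2k)}$ with distortion $O(\log k)$ [Mat96]. We scale this embedding so that it expands all distances by at least 2, and compose it with Lemma 16 and Theorem 10.

**Corollary 17.** *Let $X$ be a metric space with $k$ points and nonzero distances in $[1,U]$. There is a random map from sequences in $X$ to time series that multiplies the complexity by $\operatorname{polylog}(nkU)$ and has the following properties. The distance between the images of $P$ and $Q$ is always at most $d_{dF}(P,Q)$. For any two sequences of length at most $n$, it is at least $d_{dF}(P,Q)/O(\log^3k\,\log^3(nkU))$ with probability at least $1-1/n$.*

## 6 A Lower Bound for Pointwise Maps

The loss in Corollary 9 cannot be made constant, even if the function is chosen with knowledge of the curves. We construct two curves that differ by one extra loop. A matching can postpone this loop until the function cannot see it.

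**Theorem 18.** *For every sufficiently large $n$ there are curves $P,Q$ in $\mathbb R^4$, of complexity at most $n$ and with edges of length at most 1, such that $d_F(P,Q)=\Omega(\sqrt{\log n})$ and*
$$d_F(f\circ P,f\circ Q)\le2$$
*for every 1-Lipschitz function $f:\mathbb R^4\to\mathbb R$.*

*Proof.* Fix a triangulated polyhedral projective plane in $\mathbb R^4$ with edges of length at most 1. Scale it by an integer $\ell$ and subdivide each triangle regularly into $\ell^2$ triangles. The resulting surface $S$ has $O(\ell^2)$ edges, each of length at most 1. A polyhedron is a retract of a neighborhood. So there is a constant $\kappa>0$ such that two paths on $S$ with common endpoints and Fréchet distance less than $\kappa\ell$ are homotopic.

*A cycle on which $f$ is almost constant.* Given $f$, color each vertex $v$ by the parity of $\lfloor f(v)\rfloor$. The two induced subcomplexes are deformation retracts of two open sets that cover $S$. We use the classical argument of Lusternik and Schnirelmann. If the nonzero class in $H^1(S;\mathbb Z_2)$ vanished on both sets, then its cup square would vanish, which it does not. So there is a monochromatic, non-contractible simple cycle. Adjacent vertices of equal color have the same value of $\lfloor f\rfloor$. Hence, along this cycle, $f$ stays within 2 of its value at any vertex of the cycle.

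*A sequence containing all cycles.* A *move* changes a closed walk in one of three ways. It inserts or deletes a backtrack $uvu$, it inserts or deletes the boundary of a triangle, or it moves the base point by conjugating with an edge. Two walks related by a move have Fréchet distance at most 1.

Any two non-contractible simple cycles $\gamma,\gamma'$ are connected by $\operatorname{poly}(\ell)$ moves. To see this, first move the base point of $\gamma$ to that of $\gamma'$. Since $\pi_1(S)=\mathbb Z_2$, the walk $\gamma^{-1}\gamma'$ lifts to a closed walk on the sphere that covers $S$. Up to backtracks, this walk is a product of polynomially many conjugated fundamental cycles of a spanning tree. Each of these bounds a disk, whose $O(\ell^2)$ triangles can be removed one by one. So polynomially many moves turn $\gamma$ into $\gamma\gamma^{-1}\gamma'$, and then into $\gamma'$.

There are $2^{O(\ell^2)}$ simple cycles. We thus obtain a sequence $\gamma_0,\dots,\gamma_r$ of non-contractible closed walks, of total complexity $2^{O(\ell^2)}$, that contains every non-contractible simple cycle. Consecutive walks differ by one move. Define
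$$P=\gamma_0\gamma_1\cdots\gamma_r,\qquad Q=\gamma_0\gamma_0\gamma_1\cdots\gamma_r,$$
where consecutive base points are joined by an edge if they differ. The two curves have the same endpoints and are not homotopic. So $d_F(P,Q)\ge\kappa\ell$, and we can take $\ell=\Theta(\sqrt{\log n})$.

*The matching.* Given $f$, let $\gamma_k$ be the cycle found above. Match the initial walks $\gamma_0$ to each other. For $j=1,\dots,k$, match $\gamma_j$ in $P$ to the next walk of $Q$, which is $\gamma_{j-1}$. Each joining edge is traversed while the other curve waits at one of its endpoints. So far, the cost is at most 1. Now $P$ waits at the base point of $\gamma_k$ while $Q$ traverses $\gamma_k$. After applying $f$, this costs at most 2. The remaining parts of the two curves are identical. ∎

## 7 Conclusions

We have shown that time series capture the Fréchet distance in every fixed dimension, and the discrete distance over every finite metric space, up to polylogarithmic factors. For polynomially bounded spread, a randomized polylogarithmic approximation in $n\operatorname{polylog}n$ time therefore exists in all fixed dimensions if it exists in 1D. We do not obtain such an algorithm.

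Two questions about the embedding remain. For pointwise maps, there is a gap between $\sqrt{\log n}$ and $\log^3n$. For general maps, Theorem 18 does not apply, and we do not know whether constant distortion is possible with near-linear complexity.

## A Proof of Lemma 1

Extend the list by the first and the last point of every $X_i$, each as a one-point time series. Call the entries of the extended list *blocks*. To obtain $\operatorname{join}(X)$, concatenate the blocks and place a *separator* vertex of value $5M$ before, between and after them. The upper bound follows by matching corresponding blocks and corresponding separators.

For the lower bound, take a matching of $x=\operatorname{join}(X)$ and $y=\operatorname{join}(Y)$ of cost $\varepsilon$. We may assume $\varepsilon<M$, since $d_F(X_i,Y_i)\le2M$ for all $i$.

The set $\{y>2M\}$ has one component for each separator. When $x$ is at a separator, $y$ is in one of these components. Between two separators of $x$, the curve $y$ drops below $2M$. Both curves have the same number of separators, so the $j$-th separator of $x$ is matched into the $j$-th component. Consequently, while $x$ is in its $j$-th block, $y$ is in its own $j$-th block or on one of the two adjacent edges. The same holds with $x$ and $y$ exchanged.

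Suppose that the $j$-th blocks are single points $a$ and $b$. When $x$ is at $a$, we have $y\ge b$, so $b\le a+\varepsilon$. By symmetry, $|a-b|\le\varepsilon$. Hence, corresponding endpoints of $X_i$ and $Y_i$ are within distance $\varepsilon$.

Now fix $i$. Turn the matching into one of $X_i$ and $Y_i$ by letting each curve wait at the first point of its block beforehand, and at the last point afterwards. Let $a$ and $b$ be the two first points.

Consider a time $t$ at which $y$ is in its block and $x$ has not yet reached its own. Then $x$ is on the edge descending to $a$. It was already on this edge when $y$ was at $b$. So
$$a\le x(t)\le b+\varepsilon\le a+2\varepsilon,$$
and therefore $|a-y(t)|\le3\varepsilon$. The other cases in which exactly one curve is in its block are symmetric. When both curves are in their blocks, the distance is at most $\varepsilon$. When neither is, both wait, so no new pair of points occurs. Thus $d_F(X_i,Y_i)\le3\varepsilon$. ∎
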